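# An explicit basis for every Garsia–Haiman module, and the n! theorem over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every partition μ of n we construct an explicit basis of the Garsia–Haiman module. It is indexed by the n! fillings of μ, given by divided differences, and graded by the Haglund–Haiman–Loehr statistics. The proof is elementary and does not use Haiman's n! theorem. It shows that the n! theorem holds over ℤ and over every field. Along the way we prove, in every characteristic, that the powers of the ideal of alternants are the symbolic powers of the ideal of the big diagonal.

## 1. Introduction

### 1.1. The problem and previous results

Identify a partition μ of n with its set of cells $\{(c,r):0\le c<k,\ 0\le r<\lambda_c\}$, where $\lambda_0\ge\dots\ge\lambda_{k-1}$ are the column heights. For an n-element set $D\subset\mathbb N^2$ put

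$$\Delta_D=\det(x_i^cy_i^r)_{1\le i\le n,\ (c,r)\in D}.$$

Then $\Delta_\mu$ has bidegree $(d_x,d_y)=\sum_{(c,r)\in\mu}(c,r)$. The Garsia–Haiman module $\mathcal H_\mu$ is the ℚ-span of the partial derivatives of all orders of $\Delta_\mu$.

Garsia and Haiman [8] conjectured that $\dim\mathcal H_\mu=n!$, which implies Macdonald positivity [13]. Haiman [14] proved this using Hilbert schemes. Griffeth [11] recently gave a second proof, using Cherednik algebras and Hermitian metrics. Both proofs are in characteristic zero, and neither produces a basis.

Aval [3] stresses the two questions that remained: to find explicit bases and to find a combinatorial proof. Bases were known in the following cases:

- hooks; see Aval [3] and Adin–Remmel–Roichman [1];
- two-column shapes, by Assaf–Garsia [2];
- for every μ, the part of degree zero in one set of variables [3, 5, 9];
- for every μ, the part of top degree in one set of variables; see [3] and Chou [6].

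The general case is stated as open in [6, Problem 1]. We answer both questions for every μ.

### 1.2. The construction

A *filling* is a bijection $\sigma:\mu\to\{1,\dots,n\}$. We recall the statistics of [12], with $\sigma(c,-1)=\infty$.

The statistic $\operatorname{maj}\sigma$ is the sum of $\lambda_c-r$ over the cells with $\sigma(c,r)>\sigma(c,r-1)$. The statistic $\operatorname{inv}\sigma$ counts the pairs of cells $(c',r),(c,r)$ with $c'<c$ for which some cyclic rotation of

$$\big(\sigma(c,r),\ \sigma(c',r),\ \sigma(c',r-1)\big)$$

is increasing. Each of these conditions holds for exactly half of the fillings (for maj, at cells with $r\ge1$). Hence

$$\sum_\sigma(\operatorname{inv}\sigma,\operatorname{maj}\sigma)=\frac{n!}{2}(d_x,d_y).\tag{1}$$

**The polynomial of a motion.** Let m be a positive integer. A *motion* is a continuous piecewise linear map $z:[0,m]\to\mathbb R^n$ with $z(0)=0$ and nondecreasing coordinates. It comes with times $0=\tau_0<\dots<\tau_s=m$ that include all its breakpoints. Think of n particles on the circle ℝ/ℤ. Particles i and j *meet* when $z_i-z_j\in\mathbb Z$.

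Write $a_+=\max(a,0)$ and $p_{ij}(\tau)=\lceil\tau+z_i(\tau)-z_j(\tau)\rceil$. Let $T_l$ be multiplication by

$$\prod_i y_i^{\lfloor z_i(\tau_l)\rfloor-\lfloor z_i(\tau_{l-1})\rfloor}\ \prod_{i\ne j}(x_i-x_j)^{(p_{ij}(\tau_l)-p_{ij}(\tau_{l-1}))_+}.\tag{2}$$

The group $S_n$ permutes the x's and y's simultaneously. For $C\subset\{1,\dots,n\}$ define the divided difference

$$\partial_C=\prod_{i<j\text{ in }C}(x_i-x_j)^{-1}\sum_{w\in S_C}\operatorname{sgn}(w)\,w .$$

Let $\partial^{(l)}$ be the product of the $\partial_C$ over the classes C of particles that meet at time $\tau_l$. The *polynomial of the motion* is

$$\Phi=\frac{\partial^{(s)}T_s\cdots\partial^{(1)}T_1(1)}{\prod_{i<j}(x_i-x_j)^{m_{ij}}},\tag{3}$$

where $m_{ij}=m$ if i and j meet at time m, and $m_{ij}=m+1$ otherwise. We also allow multiplications by polynomials in x to be *inserted* anywhere in the numerator. Proposition 1 shows that Φ is always a polynomial.

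**The motion of a filling σ.** Put $N=n+k$ and $m=n+1$. Let $b_{c,-1}=c/N$. Let $b_{c,r}$ be the least number greater than $b_{c,r-1}$ that is congruent to $-\sigma(c,r)/N$ modulo 1. Particle $\sigma(c,r)$ has position

$$z_{\sigma(c,r)}(\tau)=r\tau+o_{c,r}(\tau),$$

where the *offsets* $o_{c,r}$ move as follows.

1. During $[0,1]$, all offsets in column c move linearly from 0 to $b_{c,-1}$.
2. The cells then take *turns*, each lasting one unit of time. Rows go from $r=0$ upwards, and within a row c decreases. In the turn of $(c,r)$, the offsets $o_{c,r'}$ with $r'\ge r$ move linearly from $b_{c,r-1}$ to $b_{c,r}$. All other offsets stay fixed.

A particle in row r always has speed in $[r,r+1)$. Offsets in different columns are incongruent modulo 1 on $(0,1]$ and at all positive integer times. So there are finitely many meeting times, and m is not one of them. Take the $\tau_l$ to be the integers in $[0,m]$ together with the meeting times.

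For each pair of columns $c'<c$ of equal height, we insert factors $x_i$, called *marks*, where i is the top entry of column c. One mark goes at the start, before $T_1$ acts. Another goes just after $\partial^{(l)}$ whenever the top particles of the two columns meet at a time $\tau_l$ in the turn of a cell of column c.

Let $F_\sigma$ be the resulting polynomial (3). For example, up to sign, a row of two cells gives $(x_1-x_2)^3$ and $x_1(x_1-x_2)^3$. A column of two cells gives $(y_1-y_2)^3$ and $y_2(y_1-y_2)^3$.

### 1.3. Results

For a filling π, let $\rho_\pi$ be the point with $(x_{\pi(c,r)},y_{\pi(c,r)})=(c,r)$.

**Theorem A.** *For every partition μ, the n! polynomials*

$$B_\sigma=\sum_{\pi}\frac{F_\sigma(\rho_\pi)}{\Delta_\mu(\rho_\pi)^{n+2}}\Big(\sum_{(c,r)\in\mu}c\,x_{\pi(c,r)}\Big)^{d_x-\operatorname{inv}\sigma}\Big(\sum_{(c,r)\in\mu}r\,y_{\pi(c,r)}\Big)^{d_y-\operatorname{maj}\sigma}$$

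*form a basis of $\mathcal H_\mu$.*

Now let $\Bbbk$ be ℤ or a field, and let $P=\Bbbk[x_1,y_1,\dots,x_n,y_n]$. Let $\varepsilon:P\to\Bbbk$ be the linear map sending each monomial to its coefficient in $\Delta_\mu$. Put

$$R_\mu=P/\{f:\varepsilon(fP)=0\}.$$

Over ℚ, the map $f\mapsto f(\partial)\Delta_\mu$ identifies $R_\mu$ with $\mathcal H_\mu$. In general, $R_\mu$ is the divided power form of the module.

Let J be the ideal generated by all the $\Delta_D$. Put $I_{ij}=(x_i-x_j,\,y_i-y_j)$ and $J^{(m)}=\bigcap_{i<j}I_{ij}^m$.

**Theorem B.** *Over ℤ we have $F_\sigma\in J^{n+1}$. Write $F_\sigma$ in any way as a bihomogeneous combination of products $\Delta_{D_1}\cdots\Delta_{D_{n+1}}$, and let $f_\sigma\in\mathbb Z[x,y]$ be the coefficient of $\Delta_\mu^{n+1}$. Then $f_\sigma$ has bidegree $(\operatorname{inv}\sigma,\operatorname{maj}\sigma)$, and the $f_\sigma$ form a basis of $R_\mu$ over ℤ and over every field. In particular, in every characteristic, $\dim R_\mu=n!$ and*

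$$\operatorname{Hilb}(R_\mu;q,t)=\sum_\sigma q^{\operatorname{inv}\sigma}t^{\operatorname{maj}\sigma}.$$

**Theorem C.** *Over ℤ and over every field, $J^m=J^{(m)}$ for all $m\ge1$.*

In characteristic zero, the dimension and Theorem C are due to Haiman [14], and the Hilbert series follows from [12, 14]. The basis for general μ is new even in characteristic zero. I know of no earlier proof of the dimension formula or of Theorem C in characteristic $p\le n$, or over ℤ. The proofs of Theorems A–C use no results about Hilbert schemes or Macdonald polynomials.

Unlike Aval's basis for hooks, ours does not consist of monomial derivatives of $\Delta_\mu$. We do not settle the question of an explicit monomial basis.

**Sources of the method.** The operators in (3) are adapted from Webster's cylindrical KLRW diagrams for Coulomb branches [16], in the case of the Jordan quiver. Time plays the role of the flavour parameter, as in [4]. Lemmas 2 and 3 are an algebraic counterpart of the cell decomposition of unramified affine Springer fibres [10], which Kivinen [15] related to $J^{(m)}$. Section 5 is a variant of the orbit method of [8].

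## 2. Motions

In this section $\Bbbk$ may be any unique factorization domain.

**Proposition 1.** *With any insertions, the expression (3) lies in $J^{(m)}$.*

*Proof.* Let L be obtained from P by inverting all $y_i$ and all $x_i-x_j$. Let $\operatorname{ord}_{ij}$ and $\nu_{ij}$ be the valuations given by order of vanishing along $(x_i-x_j)$ and $I_{ij}$, respectively. Both are invariant under the transposition $s_{ij}$.

At time τ put $e_{ij}=p_{ij}+p_{ji}$. When $e_{ij}$ is even, put

$$h_{ij}=\tfrac12(p_{ij}-p_{ji})-\lfloor z_i\rfloor+\lfloor z_j\rfloor .$$

Let $\Lambda(\tau)$ be the set of $F\in L$ such that, for all $i\neq j$:

- (a) $\nu_{ij}F\ge e_{ij}$;
- (b) $\operatorname{ord}_{ij}F\ge e_{ij}/2$;
- (c) if $e_{ij}$ is even, then $\operatorname{ord}_{ij}\big((1-s_{ij})(y_i^{h_{ij}}F)\big)>e_{ij}/2$.

Clearly $1\in\Lambda(0)$. We follow these conditions through (3).

*Insertions.* For a fixed pair, the conditions are preserved by multiplication by a rational function $g(x)$ with $\operatorname{ord}_{ij}g\ge0$. For (c), use

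$$(1-s_{ij})(gG)=g(1-s_{ij})G+(g-s_{ij}g)\,s_{ij}G$$

and $\operatorname{ord}_{ij}(g-s_{ij}g)\ge1$.

*The operator $T_l$ maps $\Lambda(\tau_{l-1})$ into $\Lambda(\tau_l)$.* Suppose $p_{ij}$ and $p_{ji}$ change by a and a′. Then $e_{ij}$ changes by $a+a'$, while both valuations increase by $a_++a'_+$. This gives (a) and (b).

If $(a,a')\neq(0,0)$, then $a_++a'_+>(a+a')/2$. So (b) becomes strict, which gives (c). If $a=a'=0$, let h and h′ be the old and new values of $h_{ij}$. Then $y_i^{h'}T_l$ is $y_i^h$ times an $s_{ij}$-invariant monomial in y times a polynomial in x. So (c) is preserved.

*The operator $\partial^{(l)}$ preserves $\Lambda(\tau_l)$.* By the usual formula for the divided difference of a longest permutation, $\partial_C$ is, up to sign, a composite of operators $(x_i-x_j)^{-1}(1-s_{ij})$ with $i,j\in C$. It suffices to treat one such operator. Put $u=x_i-x_j$.

Since $z_i-z_j\in\mathbb Z$, we have $e_{it}=e_{jt}$ and $h_{it}=h_{jt}$ for $t\ne i,j$. Also $e=e_{ij}$ is even and $h_{ij}=0$. Thus $s_{ij}$ preserves $\Lambda(\tau_l)$. Division by u preserves the conditions for every pair other than $\{i,j\}$.

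For that pair, $(F-s_{ij}F)/u$ satisfies (b) because F satisfies (c). It satisfies (c) because it is symmetric. For (a), note that the residue field of $\nu_{ij}$ is generated by the classes of the variables and of $(y_i-y_j)/u$, so $s_{ij}$ acts trivially on it. Apply this to $F/u^e$. Since e is even, we get $\nu_{ij}(F-s_{ij}F)\ge e+1$, as required.

*Conclusion.* The numerator of (3) lies in $\Lambda(m)$ and has no negative powers of y. At time m we have $e_{ij}=m+m_{ij}$ and $\lceil e_{ij}/2\rceil=m_{ij}$. So Φ is a polynomial by (b), and $\nu_{ij}\Phi\ge m$ by (a). ∎

### Histories

Expand (3) by choosing one permutation $w_l$ from each $\partial^{(l)}$. Call such a choice a *history*. Say that *passenger* $w_s\cdots w_l(j)$ *rides* particle j during $[\tau_{l-1},\tau_l]$. Each particle carries one passenger, and passengers change particles only at meetings. After the last exchange, passenger i is on particle i.

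Let $\tilde z_i(\tau)$ be the distance travelled by passenger i. It differs by an integer from the position of the particle being ridden. In particular $\tilde z_i(m)\equiv z_i(m)$ modulo 1. The exponents in (2) are unchanged by integer shifts of positions. Therefore the *term* of a history in (3) is, up to sign, the product of:

- the monomial $y^{\lfloor\tilde z(m)\rfloor}$;
- the x-factors in (2), for all l, computed from $\tilde z$ instead of z;
- a factor $(x_i-x_j)^{-1}$ for each $i<j$ and each $\tau_l>0$ at which passengers i and j meet;
- the insertions, with the variable of each particle replaced by that of its current passenger;
- the inverse of the denominator in (3).

## 3. Proof of Theorem C

Fix m. For $\zeta\in\mathbb R^n$, let $W_\zeta\subset S_n$ be its stabilizer, and put

$$E_\zeta=\prod_{i<j}(x_i-x_j)^{(m-\lfloor|\zeta_i-\zeta_j|\rfloor)_+}.$$

Call F *W-covariant* if $wF=\operatorname{sgn}(w)^mF$ for all $w\in W$. For example, $E_\zeta$ is $W_\zeta$-covariant. Let $\kappa_\zeta$ be a product of staircase monomials in x such that

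$$\sum_{w\in W_\zeta}\operatorname{sgn}(w)\,w\kappa_\zeta=\prod_{i<j,\ \zeta_i=\zeta_j}(x_i-x_j).$$

We regard elements of P as polynomials in y with coefficients in $\Bbbk[x]$. Given $\xi\in[0,1)^n$, the *ξ-norm* of $y^a$ is $\sum_i(a_i+\xi_i)^2$.

**Lemma 2.** *If $y^a$ has maximal ξ-norm among the monomials of $F\in J^{(m)}$, then its coefficient is divisible by $E_{a+\xi}$.*

*Proof.* Fix $i<j$ and put $\delta=|a_i+\xi_i-a_j-\xi_j|$. Consider the part of F whose exponents b satisfy $b_i+b_j=a_i+a_j$ and $b_t=a_t$ for $t\neq i,j$. By homogeneity it lies in $I_{ij}^m$.

On this line of exponents, only $\lfloor\delta\rfloor+1$ consecutive lattice points have norm at most that of a. So this part is a monomial in y times a form of degree at most $\lfloor\delta\rfloor$ in $y_i,y_j$. The form has $\nu_{ij}\ge m$. Expanding it in $y_j$ and $y_i-y_j$ shows that it is divisible by $(x_i-x_j)^{(m-\lfloor\delta\rfloor)_+}$. ∎

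**Lemma 3.** *Let $a\in\mathbb N^n$, $\zeta=a+\xi$ and $g\in\Bbbk[x]^{W_\zeta}$. There is a $W_\xi$-covariant $\Phi_{\zeta,g}\in J^{(m)}$ with the following properties.*

1. *For each of its monomials $y^b$, the vector $b+\xi$ lies in the convex hull of $S_n\zeta$. In particular, $y^b$ has the same degree as $y^a$, and has smaller ξ-norm unless $b\in W_\xi a$.*
2. *The coefficient of $y^a$ is $gE_\zeta$.*

*Proof.* Use the straight motion $z(\tau)=\tau\zeta/m$. Its times are 0, m, and the meeting times of particles of different speeds. Insert g at the start, and insert $\kappa_\zeta$ just before each $\partial^{(l)}$. The operator $\partial^{(s)}$ makes the numerator of (3) $W_\xi$-invariant, and the denominator is $W_\xi$-covariant.

For any history, $\tilde z(m)$ is an average, with positive weights, of the vectors $w_s\cdots w_l\zeta$. This proves (1), by strict convexity of the norm. It also shows that a history contributes to $y^a$ exactly when all $w_l$ lie in $W_\zeta$.

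The x-part of each $T_l$ is $W_\zeta$-invariant. On $W_\zeta$-invariant functions, the $W_\zeta$-part of $\partial^{(l)}\kappa_\zeta$ acts, up to sign, by dividing by $x_i-x_j$ for each meeting pair of different speeds. This preserves $W_\zeta$-invariance. So the coefficient of $y^a$ is $\pm g$ times a product of powers of the $x_i-x_j$. For $\delta=|\zeta_i-\zeta_j|$ the exponent is

$$\lceil m+\delta\rceil+\lceil m-\delta\rceil_+-\lfloor\delta\rfloor-m_{ij}=(m-\lfloor\delta\rfloor)_+,$$

because $m_{ij}=m+\lceil\delta\rceil-\lfloor\delta\rfloor$. Adjusting the sign gives (2). ∎

Let $V_p$ be the set of $S_p$-covariant elements of $J^{(m)}$, where $S_p$ permutes $1,\dots,p$.

**Lemma 4.** *For $1\le p<n$ we have $V_p\subset y_{p+1}J^{(m)}+PV_{p+1}$.*

*Proof.* Let $F\in V_p$ be nonzero and homogeneous in y. Choose $\xi'\in(0,1)^n$ with

$$\xi'_1=\dots=\xi'_{p+1}<\xi'_{p+2}<\dots<\xi'_n .$$

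Obtain $\xi\in(0,1)^n$ by decreasing $\xi'_{p+1}$ slightly. Make the change so small that strict inequalities between norms of monomials of the given degree remain strict.

Let $y^a$ have maximal ξ-norm in F, and put $\zeta=a+\xi$. By Lemma 2 and covariance, its coefficient is $gE_\zeta$ with g invariant under $W_\zeta$. We find

$$G\in V_p\cap\big(y_{p+1}J^{(m)}+PV_{p+1}\big)$$

with the same coefficient of $y^a$, and with all monomials outside the orbit $S_pa$ of smaller ξ-norm. Subtracting G removes this orbit from F. There are finitely many monomials of the given degree, so repeating the step proves the lemma.

*Case $a_{p+1}>0$.* Take $G=\Phi_{\zeta,g}$. Every coordinate of ζ exceeds $\xi_{p+1}$. By Lemma 3(1), every monomial $y^b$ of G then has $b_{p+1}+\xi_{p+1}>\xi_{p+1}$. So $y_{p+1}$ divides G. The quotient lies in $J^{(m)}$, because $\nu_{ij}(y_{p+1})=0$.

*Case $a_{p+1}=0$.* Put $\zeta'=a+\xi'$. Then $E_{\zeta'}=E_\zeta$. The group $W_{\zeta'}$ is obtained from $W_\zeta$ by adjoining $p+1$ to the block $\{i\le p:a_i=0\}$. The elementary symmetric functions of that block are polynomials in $x_{p+1}$ and those of the enlarged block. Hence $g=\sum_t x_{p+1}^tg_t$ with each $g_t$ invariant under $W_{\zeta'}$.

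Take $G=\sum_t x_{p+1}^t\Phi_{\zeta',g_t}$. Its exponents of maximal ξ′-norm lie in $S_{p+1}a$. Within that orbit, the ξ-norm is maximal exactly when $b_{p+1}=0$, that is, on $S_pa$. ∎

**Lemma 5.** $V_n\subset J^m$.

*Proof.* Use the same reduction with $\xi=0$. Given a and a $W_a$-invariant g, we need an element of $V_n\cap J^m$ whose coefficient of $y^a$ is $gE_a$ and whose monomials outside $S_na$ have smaller norm.

For $0\le t<m$ put $a_i^{(t)}=\lfloor(a_i+t)/m\rfloor$. These vectors are similarly ordered and sum to a. The number of t with $a_i^{(t)}=a_j^{(t)}$ is $(m-|a_i-a_j|)_+$. For $W_{a^{(t)}}$-invariant polynomials $g_t(x)$, consider

$$\prod_{t=0}^{m-1}\ \sum_{w\in S_n}\operatorname{sgn}(w)\,w\big(g_t\,\kappa_{a^{(t)}}\,y^{a^{(t)}}\big)\in V_n\cap J^m .$$

Its exponents have the form $\sum_tw_ta^{(t)}$. By the rearrangement inequality, their norms are at most that of a. Equality requires the vectors $w_ta^{(t)}$ to be similarly ordered, so that $w_ta^{(t)}=wa^{(t)}$ for a single w. Hence the monomials outside $S_na$ have smaller norm, and the coefficient of $y^a$ is $E_a\prod_tg_t$.

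It remains to see that the products $\prod_tg_t$ span $\Bbbk[x]^{W_a}$. Their span is a ring. Each set $\{i:a_i\ge b\}$ is a union of level sets of $a^{(t)}$ for $t\equiv-b\pmod m$. So the ring contains the coefficients of $\prod_{a_i\ge b}(1+x_iX)$. Dividing power series in X, it contains those of $\prod_{a_i=b}(1+x_iX)$. These generate $\Bbbk[x]^{W_a}$. ∎

Since $V_1=J^{(m)}$, Lemmas 4 and 5 give

$$J^{(m)}\subset(y_1,\dots,y_n)J^{(m)}+J^m.$$

Induction on the y-degree gives $J^{(m)}\subset J^m$. The reverse inclusion holds because $\Delta_D\in I_{ij}$. This proves Theorem C. ∎

## 4. Degrees and triangularity

From now on $m=n+1$, and we use the motion of a filling σ. Introduce indeterminates $\alpha_0,\dots,\alpha_{k-1}$. Replace each mark $x_i$ belonging to columns $c'<c$ by $x_i-\alpha_{c'}$, and call the resulting polynomial $\widehat F_\sigma$. It specializes to $F_\sigma$ at $\alpha=0$. It is bihomogeneous if the α's count towards the x-degree. By Proposition 1 and Theorem C, its coefficients with respect to α lie in $J^m$, over ℤ.

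Call a history *level* if each passenger rides particles of only one row. Passenger i then stays in the row $r_i$ containing i in σ. Its offset $\tilde o_i=\tilde z_i-r_i\tau$ is nondecreasing.

**Lemma 6.** *The term of a level history is*

$$\pm\,y^{\lfloor\tilde z(m)\rfloor}\cdot(\text{marks})\cdot\prod_{i<j,\ r_i=r_j}(x_i-x_j)^{m-u_{ij}}\prod_{r_j=r_i+1}(x_i-x_j)^{v_{ij}}.\tag{4}$$

*Here $u_{ij}$ counts the meetings of passengers i and j in $(0,m]$, and $v_{ij}$ counts the upward jumps of $\lceil\tilde o_i-\tilde o_j\rceil$.*

*Proof.* Put $\delta=\tilde z_j-\tilde z_i$. Then $\delta(m)\notin\mathbb Z$ and $m_{ij}=m+1$.

If $r_i=r_j$, both functions $\tau\pm\delta$ increase. So the factors (2) contribute the exponent $2m+1$, and the total exponent is $m-u_{ij}$.

If $r_j>r_i$, then δ increases strictly, so there are $\lfloor\delta(m)\rfloor$ meetings. The function $\tau+\delta$ contributes $m+\lceil\delta(m)\rceil$. This exactly cancels the meetings and the denominator. What remains is the number of upward jumps of $\lceil\tau-\delta\rceil$. For $r_j\ge r_i+2$ the function $\tau-\delta$ decreases. For $r_j=r_i+1$ it equals $\tilde o_i-\tilde o_j$. ∎

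**Lemma 7.** *$F_\sigma$ has bidegree $(md_x+\operatorname{inv}\sigma,\ md_y+\operatorname{maj}\sigma)$.*

*Proof.* All terms have the same bidegree, so we use the *trivial* history, in which every $w_l=1$.

The integer $\lfloor b_{c,r}\rfloor$ counts the $r'\le r$ with $\sigma(c,r')>\sigma(c,r'-1)$. Summing $mr+\lfloor b_{c,r}\rfloor$ over the cells gives the y-degree.

There are $d_x$ pairs of cells in a common row. So by (4), the x-degree exceeds $md_x$ by

$$\#\text{marks}+\sum v_{ij}-\sum u_{ij}.$$

Within a column, a lower offset never gains on a higher one, so there is no contribution. Fix columns $c'<c$. Say that a moving column *passes* another when its moving offset becomes congruent to the other's top offset. The contributions of this pair are as follows.

- During $[0,1]$, column c moves ahead of column c′. This contributes $\lambda_c$ to $\sum v_{ij}$ if $\lambda_{c'}>\lambda_c$. If the heights are equal, it contributes $\lambda_c-1$ and one mark. The total is $\lambda_c$.
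- If c passes c′ in the turn of $(c,r)$, both $\sum u_{ij}$ and $\#\text{marks}+\sum v_{ij}$ increase by $\lambda_c-r$. The total is 0.
- If c′ passes c in the turn of $(c',r)$ with $r<\lambda_c$, then $\sum u_{ij}$ increases by $\lambda_c-r$ and $\sum v_{ij}$ by $\lambda_c-r-1$. The total is −1. Turns with $r\ge\lambda_c$ contribute nothing.

So the pair contributes the number of $r<\lambda_c$ for which the interval $(b_{c',r-1},b_{c',r})$ contains no point congruent to $b_{c,r}$. This is the cyclic order condition defining inv. ∎

The next lemma is the combinatorial core of the proof. Let π be a filling with the same set of entries as σ in every row. Consider a level history whose term (4) does not vanish under

$$x_{\pi(c,r)}\mapsto\alpha_c .\tag{5}$$

This substitution is defined on (4), since two passengers in one row receive different α's. Write $\tilde o_{c,r}$ for the offset of passenger $\pi(c,r)$. Call column c *faithful* if, for every r, passenger $\pi(c,r)$ rides particle $\sigma(c,r)$ throughout.

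**Lemma 8.** *If columns $0,\dots,c-1$ are faithful, then $\tilde o_{c,r}(m)\le b_{c,r}$ for every r. If equality holds for every r, then column c is faithful.*

*Proof.* The passengers $\pi(c,r)$ ride only particles in columns $\ge c$, since the other particles are occupied. Put $h=\lambda_c-1$. We first show that, at all times,

$$\tilde o_{c,0}\le\tilde o_{c,1}\le\dots\le\tilde o_{c,h}\le o_{c,h}.\tag{6}$$

Nonvanishing forces $v_{ij}=0$ for $i=\pi(c,r)$ and $j=\pi(c,r+1)$. All offsets start at 0, so this gives every inequality but the last.

A particle in row h and column $c''>c$ is the top particle of a column of the same height as c. Passenger $\pi(c,h)$ cannot start on it, because an initial mark would become $\alpha_c-\alpha_c$. So $\tilde o_{c,h}=o_{c,h}$ on $[0,1]$.

Suppose the last inequality first fails just after a time $\tau^*\ge1$. The passenger is then riding the top particle of such a column c″, whose offset is moving. That particle meets $\sigma(c,h)$ at time $\tau^*$. The mark inserted just after this meeting becomes $\alpha_c-\alpha_c$, a contradiction. This proves (6).

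After the turn of $(c,r)$, no offset in row r and columns $\ge c$ moves again. So $\tilde o_{c,r}$ has its final value at the end of that turn. At that time $o_{c,h}=b_{c,r}$, and (6) gives the first assertion.

Now suppose equality holds for all r, and fix r′. For $r\le r'$, (6) shows that $\tilde o_{c,r'}$ equals $b_{c,r}$ at the end of the turn of $(c,r)$, and is at most $b_{c,r-1}$ at its beginning. During that turn no offset has speed greater than $b_{c,r}-b_{c,r-1}$. Hence $\tilde o_{c,r'}=o_{c,r'}$ throughout the turn.

By monotonicity the two functions also agree between these turns. Both are constant after the last one. At time 1 we have $\tilde o_{c,r'}\ge c/N=b_{c,-1}$, so monotonicity forces equality, and they agree before the first turn too. Distinct particles meet only finitely often, so the passenger rides $\sigma(c,r')$ throughout. ∎

Let $\Bbbk$ be any field, and let $K=\Bbbk(\alpha,Y)$ with indeterminates $Y_{c,r}$ for $(c,r)\in\mu$. For any filling π, let $\hat\rho_\pi$ be the point with $(x_{\pi(c,r)},y_{\pi(c,r)})=(\alpha_c,Y_{c,r})$.

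**Proposition 9.** *The $n!\times n!$ matrix $\big(\widehat F_\sigma(\hat\rho_\pi)\big)_{\sigma,\pi}$ is nonsingular over K.*

*Proof.* For every σ, the fractional part of $z_i(m)$ is $1-i/N$. Adjoin N-th roots of the Y's and multiply column π of the matrix by $\prod Y_{c,r}^{1-\pi(c,r)/N}$. In entry $(\sigma,\pi)$, a history now corresponds to the monomial $Y^\gamma$ with

$$\gamma_{c,r}=\tilde z_{\pi(c,r)}(m).$$

Order monomials first by $\sum r\gamma_{c,r}$. Break ties lexicographically, comparing variables with smaller c first. This order is compatible with multiplication.

Fix σ and put $\gamma^\sigma_{c,r}=mr+b_{c,r}$. We claim that $Y^{\gamma^\sigma}$ is the largest monomial in row σ of the matrix, and that it occurs exactly in the entry $\pi=\sigma$.

At each time, the particles in rows $\ge r$ are strictly faster than all others. So the total speed of the passengers in rows $\ge r$ of π is at most the total speed of those particles. Summing over $r\ge1$ and integrating gives

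$$\sum r\gamma_{c,r}\le\sum r\gamma^\sigma_{c,r}.$$

Equality requires each passenger $\pi(c,r)$ always to ride in row r. In that case the history is level, and π has the same row sets as σ.

The equality depends only on π and on the monomial. So the coefficient of a monomial attaining it is a sum over level histories alone, and (5) may be applied term by term.

Consider a nonvanishing term. If some column is not faithful, apply Lemma 8 to the first such column. It gives $Y^\gamma<Y^{\gamma^\sigma}$. If all columns are faithful, then $\pi=\sigma$ and the history is trivial, because no meeting occurs at time m.

For $\pi=\sigma$, the trivial history has $v_{ij}=0$ within each column, and its marks become $\alpha_c-\alpha_{c'}$ with $c\ne c'$. Its coefficient is therefore ± a product of powers of differences of distinct α's. This is nonzero in every characteristic, which proves the claim.

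Consequently $\prod_\sigma Y^{\gamma^\sigma}$ occurs in the diagonal term of the determinant and in no other term. ∎

## 5. Proof of Theorems A and B

Give each x-variable weight 1 and each y-variable weight n. Put

$$d=\operatorname{wt}\Delta_\mu=d_x+nd_y,\qquad d_\sigma=\operatorname{inv}\sigma+n\operatorname{maj}\sigma .$$

By (1), $\sum_\sigma d_\sigma=n!\,d/2$.

**Lemma 10.** *Over any field, let Z consist of n distinct points $(\alpha_c,Y_{c,r})$, $(c,r)\in\mu$, with the $\alpha_c$ distinct. Then $\Delta_\mu(Z)\ne0$. Moreover $\Delta_D(Z)=0$ whenever $D\ne\mu$ and $\operatorname{wt}\Delta_D\le d$.*

*Proof.* Put $\lambda_k=0$. For $0\le c\le k$, interpolation in x gives a polynomial vanishing on Z of the form

$$\prod_{c'<c}(x-\alpha_{c'})\cdot\Big(y^{\lambda_c}+\sum_{r<\lambda_c}g_r(x)y^r\Big),\qquad\deg g_r<k-c .$$

Its unique term of greatest weight is $x^cy^{\lambda_c}$. Every monomial outside μ is divisible by one of these terms. So on Z it equals a combination of monomials in μ of strictly smaller weight.

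Thus the monomials in μ span the functions on Z, which gives $\Delta_\mu(Z)\neq0$. For D as in the statement, expand $\Delta_D(Z)$ by multilinearity. Each resulting determinant uses n monomials from μ of total weight less than d. It has a repeated column and vanishes. ∎

Define the functional

$$\ell(g)=\sum_\pi\frac{g(\hat\rho_\pi)}{\Delta_\mu(\hat\rho_\pi)}.$$

On a monomial, ℓ is zero or a ratio $\pm\Delta_D(Z)/\Delta_\mu(Z)$. So Lemma 10 gives

$$\ell(g)=\varepsilon(g)\quad\text{if all terms of }g\text{ have weight at most }d.\tag{7}$$

Note that ε vanishes in every weight other than d.

Expand the α-coefficients of $\widehat F_\sigma$ homogeneously in products of m determinants, using for $F_\sigma$ the expansion chosen in Theorem B. By Lemma 7, $f_\sigma$ has bidegree $(\operatorname{inv}\sigma,\operatorname{maj}\sigma)$, hence weight $d_\sigma$. The ratios $\Delta_D(\hat\rho_\pi)/\Delta_\mu(\hat\rho_\pi)$ do not depend on π. So Lemma 10 yields $\hat f_\sigma\in K[x,y]$ such that, for all π,

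$$\frac{\widehat F_\sigma(\hat\rho_\pi)}{\Delta_\mu(\hat\rho_\pi)^m}=\hat f_\sigma(\hat\rho_\pi),\qquad\hat f_\sigma=f_\sigma+\text{terms of lower weight}.\tag{8}$$

By Proposition 9, the $\hat f_\sigma$ form a basis of the functions on the n! points $\hat\rho_\pi$.

*Independence.* The form $\ell(fg)$ on these functions is diagonal with nonzero entries. Hence $\det\big(\ell(\hat f_\sigma\hat f_{\sigma'})\big)\ne0$.

By (7), each factor of a nonzero term in this determinant has $d_\sigma+d_{\sigma'}\ge d$. These n! numbers sum to $n!\,d$, so each equals d. Therefore

$$\det\big(\varepsilon(f_\sigma f_{\sigma'})\big)=\det\big(\ell(\hat f_\sigma\hat f_{\sigma'})\big)\neq0 .\tag{9}$$

So the $f_\sigma$ are linearly independent in $R_\mu\otimes K$.

*Spanning.* Let g be homogeneous for the weight. Write $g=\sum a_\sigma\hat f_\sigma$ as functions on the n! points. Let e be the largest of $\operatorname{wt}g$ and the $d_\sigma$ with $a_\sigma\ne0$.

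Multiply $g-\sum a_\sigma\hat f_\sigma$ by any monomial of weight $d-e$ and apply (7). This shows that its part of weight e is zero in $R_\mu\otimes K$. Independence forces $e=\operatorname{wt}g$, so g lies in the span of the $f_\sigma$. Thus the $f_\sigma$ form a basis over K, and hence over $\Bbbk$.

*The integers.* The left side of (9) is an integer that is nonzero in every field, so it is ±1. Expand an integer polynomial in the basis $f_\sigma$ over ℚ. Pairing with the $f_{\sigma'}$ shows that the coefficients are integers. This proves Theorem B. ∎

*Proof of Theorem A.* Work over ℚ. Lemma 10 also applies to $\alpha_c=c$ and $Y_{c,r}=r$. So (7) and (8) hold with $\rho_\pi$ and $F_\sigma$ in place of $\hat\rho_\pi$ and $\widehat F_\sigma$. For every monomial $x^ay^b$ of bidegree $(d_x-\operatorname{inv}\sigma,\ d_y-\operatorname{maj}\sigma)$ they give

$$\sum_\pi\frac{F_\sigma(\rho_\pi)}{\Delta_\mu(\rho_\pi)^{m+1}}\,(x^ay^b)(\rho_\pi)=\varepsilon(f_\sigma x^ay^b).$$

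By the multinomial theorem, the coefficient of $x^ay^b$ in $B_\sigma$ is

$$\frac{(d_x-\operatorname{inv}\sigma)!\,(d_y-\operatorname{maj}\sigma)!}{a!\,b!}\;\varepsilon(f_\sigma x^ay^b).$$

Its coefficient in $f_\sigma(\partial)\Delta_\mu$ is $\varepsilon(f_\sigma x^ay^b)\big(\prod_{(c,r)\in\mu}c!\,r!\big)/(a!\,b!)$. So $B_\sigma$ is a nonzero multiple of $f_\sigma(\partial)\Delta_\mu$, and Theorem A follows from Theorem B. This also shows that the class of $f_\sigma$ in $R_\mu$ does not depend on the chosen expansion. ∎

## 6. The Procesi bundle in every characteristic

Let $\Bbbk$ be an algebraically closed field, and let H be the Hilbert scheme of n points in $\mathbb A^2_\Bbbk$. By Fogarty [7], H is smooth and irreducible. The isospectral Hilbert scheme $X_n\subset H\times(\mathbb A^2)^n$ is the reduced closure of the locus of reduced subschemes together with an ordering of their points.

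**Corollary 11.** *In every characteristic, $X_n$ is Gorenstein, and $X_n\to H$ is finite and flat of degree n!. Its fibre over the monomial ideal of μ is $\operatorname{Spec}R_\mu$.*

*Proof.* We follow Haiman's argument [13]. Let $\mathcal B$ be the tautological bundle of algebras on H. On $\mathcal B^{\otimes n}$ consider the bilinear form given by multiplication followed by the projection to $\bigwedge^n\mathcal B$.

At a reduced subscheme, this form is diagonal and supported on the n! orderings of the points. So its rank is at most n! everywhere. At the monomial ideal of μ the form is $\varepsilon(fg)$, which has rank n! by Theorem B. The locus of smaller rank is closed and torus-stable, and it contains no monomial ideal. Every ideal degenerates to a monomial ideal under the torus, so this locus is empty.

The quotient $\mathcal P$ of $\mathcal B^{\otimes n}$ by the radical of the form is therefore a locally free sheaf of algebras of rank n!, with the stated fibres. It carries a perfect invariant pairing. Thus $\operatorname{Spec}\mathcal P$ is finite and flat over H with Gorenstein fibres, and so is Gorenstein. Over the reduced subschemes it agrees with $X_n$. By flatness it is the scheme-theoretic closure of that open part, so it equals $X_n$. ∎

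## References

1. R. M. Adin, J. B. Remmel, Y. Roichman, *The combinatorics of the Garsia–Haiman modules for hook shapes*, Electron. J. Combin. 15 (2008); arXiv:math/0703308.
2. S. Assaf, A. Garsia, *A kicking basis for the two-column Garsia–Haiman modules*, FPSAC 2009; arXiv:0905.2333.
3. J.-C. Aval, *Bases explicites et conjecture n!*, arXiv:0711.0899; *Monomial bases related to the n! conjecture*, Discrete Math. 224 (2000), 15–35.
4. A. Braverman, M. Finkelberg, H. Nakajima, *Line bundles on the Coulomb branches*, arXiv:1805.11826.
5. E. Carlsson, R. Chou, *A descent basis for the Garsia–Procesi module*, arXiv:2403.16278.
6. R. Chou, *Bases for the top-degree Garsia–Haiman module*, arXiv:2610.39061.
7. J. Fogarty, *Algebraic families on an algebraic surface*, Amer. J. Math. 90 (1968), 511–521.
8. A. M. Garsia, M. Haiman, *A graded representation model for Macdonald's polynomials*, Proc. Natl. Acad. Sci. USA 90 (1993), 3607–3610; *Some natural bigraded $S_n$-modules and q,t-Kostka coefficients*, Electron. J. Combin. 3(2) (1996), R24.
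9. A. M. Garsia, C. Procesi, *On certain graded $S_n$-modules and the q-Kostka polynomials*, Adv. Math. 94 (1992), 82–138.
10. M. Goresky, R. Kottwitz, R. MacPherson, *Homology of affine Springer fibers in the unramified case*, Duke Math. J. 121 (2004), 509–561.
11. S. Griffeth, *The n! theorem via quaternionic rotation of Cherednik algebras*, arXiv:2611.27113.
12. J. Haglund, M. Haiman, N. Loehr, *A combinatorial formula for Macdonald polynomials*, J. Amer. Math. Soc. 18 (2005), 735–761.
13. M. Haiman, *Macdonald polynomials and geometry*, MSRI Publications 38 (1999), 207–254.
14. M. Haiman, *Hilbert schemes, polygraphs and the Macdonald positivity conjecture*, J. Amer. Math. Soc. 14 (2001), 941–1006.
15. O. Kivinen, *Unramified affine Springer fibers and isospectral Hilbert schemes*, Selecta Math. 26 (2020).
16. B. Webster, *Coherent sheaves and quantum Coulomb branches II: quiver gauge theories and knot homology*, arXiv:2211.02099.
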